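# Cutting quantum higher Teichmüller spaces by scattering, and tensor products of positive representations in all Dynkin types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Frenkel–Ip conjecture that positive representations of a split real quantum group are closed under tensor product, in every Dynkin type. We deduce it from the Hilbert space form of the Fock–Goncharov modular functor conjecture, which we prove for every split semisimple group and every essential curve whose complementary components contain marked points. The cutting isomorphism is the wave operator of the quantum Dehn twist.

## 1. Results

Let $G$ be a split semisimple adjoint group of rank $r$, and fix $\hbar>0$. Let $\mathfrak a$ be the real span of the simple roots $\alpha_i$, with an inner product invariant under the Weyl group $W$. Put
$$d_i=\tfrac12(\alpha_i,\alpha_i),\quad N=\ell(w_0),\quad \lambda^*=-w_0\lambda,\quad C=\{\lambda\in\mathfrak a:(\lambda,\alpha_i)<0\text{ for all }i\}.$$

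A *marked surface* $S$ is a compact oriented surface with finitely many marked points, at least one on each boundary circle, that admits an ideal triangulation. Interior marked points are *punctures*. Fock–Goncharov [FG09] and Goncharov–Shen [GS] attach to $G$, $S$ and a central character $\chi$ a Hilbert space $\mathcal H_{S,\chi}$, on which mapping classes act projectively.

Let $S'$ be obtained by cutting $S$ along a simple closed curve $c$ and shrinking the new circles to punctures $o_\pm$. The *modular functor conjecture* [FG09, Conjecture 6.2] predicts that $\mathcal H_{S,\chi}$ is, equivariantly, a direct integral of the Hilbert spaces of $S'$. The related conjecture of Frenkel and Ip [FI] predicts that the positive representations $\mathcal P_\lambda$ of $U_q(\mathfrak g)$, $q=e^{\pi i\hbar}$, are closed under tensor product.

**Previous results.**

- In rank one, Ponsot–Teschner [PT] decomposed the tensor product, Kashaev [Ka] diagonalized the Dehn twist, and Teschner [Te] treated the modular functor.
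- In type $A_n$, Schrader–Shapiro decomposed the tensor product [SS17, SS18], using explicit eigenfunctions of the $q$-Toda chain. They also proved the algebraic modular functor conjecture for $PGL_{n+1}$ [SS25], and have announced the analytic one (see [GS]).
- In general type, Ip [Ip17] proved closure after restriction to the Borel subalgebra. De Commer–Janssens–Malfait [DJM] recently constructed the locally compact quantum Borel groups in classical types.

To my knowledge, neither conjecture was known for any simple group outside type $A$.

**Theorem A.** *Suppose that $c$ does not bound a disc or a once-punctured disc, and that every component of $S\setminus c$ contains a marked point. For every $G$, $\hbar$ and $\chi$ there is a unitary isomorphism*
$$\mathcal H_{S,\chi}\;\cong\;\int_C^\oplus \mathcal H_{S',(\chi,\lambda,\lambda^*)}\,d\lambda ,$$
*where $\lambda,\lambda^*$ are the values of the Casimirs at $o_+,o_-$. It has the following properties.*

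1. *A mapping class preserving $\chi$, $c$ and the two sides of $c$ acts fibrewise. On almost every fibre it acts, up to a phase, as the induced mapping class of $S'$.*
2. *The Dehn twist $D$ along $c$, with the direction fixed in §6, acts by $\exp(-i|\lambda|^2/4\pi\hbar)$ up to a constant phase.*
3. *In the adapted charts of §6, the logarithmic cluster coordinates of $S'$ are strong resolvent limits, under iteration of $D$, of sums of those of $S$.*

**Theorem B.** *For every finite-dimensional simple Lie algebra $\mathfrak g$ and all $\lambda,\mu$, there is a unitary isomorphism*
$$\mathcal P_\lambda\otimes\mathcal P_\mu\;\cong\;\int_C^\oplus \mathcal P_\nu\otimes\mathcal M_{\lambda\mu}^\nu\,d\nu$$
*intertwining the generators $E_i,F_i,K_i$ as self-adjoint operators. The multiplicity space $\mathcal M^\nu_{\lambda\mu}\cong L^2(\mathbb R^{N-r})$ is the Hilbert space of the three-punctured sphere.*

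Theorem B settles the Frenkel–Ip conjecture. Theorem A covers all nonseparating curves, but not separating curves with an unmarked side. It concerns Hilbert spaces, mapping classes and cluster coordinates. I do not prove the further predictions of [FG09, GS] about Schwartz spaces, algebras of regular functions, or other cluster symmetries.

**Method.** Sun and Yagi [SY] solve the tetrahedron equation by realizing moves on words as mutations, so that a classically trivial loop of moves becomes an exact identity of unitary operators. We apply this idea to two cyclic words moving through each other, which is what a Dehn twist does. The resulting identities bound the total interaction over infinitely many twists (§4). That bound gives asymptotic completeness (§5), by Kato's method of smooth operators and in the spirit of Lavine's theorem on repulsive potentials [RS]. No eigenfunctions are needed. The limit in (3) quantizes the classical spiralling of a triangulation towards $c$.

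## 2. Background

We write $\lesssim$ for an inequality up to a constant factor.

### 2.1 The quantum dilogarithm

For $\tau>0$ let
$$\Phi(z)=\exp\Big(-\frac14\int_{\mathbb R+i0}\frac{e^{-iwz}}{\sinh \pi w\,\sinh\pi\tau w}\frac{dw}{w}\Big),\qquad \varphi=2\pi i\tau\,(\log\Phi)' .$$
On $\mathbb R$ we have $|\Phi|=1$, and $\log\Phi$ and its derivatives vanish at $-\infty$.

Differentiating the integral shows that $\varphi''$ is the convolution of two logistic densities, of scales $1$ and $\tau$. So $\varphi''$ is positive and log-concave, $|\varphi'''|\le\varphi''$, and $\varphi'''\ge2\kappa\varphi''$ near $-\infty$ for some $\kappa>0$. Integrating from $-\infty$ gives, for real $z,s$,
$$\min(1,e^z)\lesssim\varphi(z),\qquad \varphi(z+s)\le e^{|s|}\varphi(z),\qquad |\Phi(z)-1|\lesssim\min(1,e^{\kappa z})\,\varphi(z)^{1/2}.\tag{1}$$

We always take $\tau=\hbar d$, where $d$ is the multiplier of the vertex being mutated, and omit it from the notation. One $\kappa$ serves for all multipliers.

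### 2.2 Mutations

Let $(\Lambda,\omega)$ be a real vector space with a skew form. A *representation* $\rho$ assigns self-adjoint operators to vectors, linearly, with $[\rho(v),\rho(w)]=2\pi i\hbar\,\omega(v,w)$ in the integrated Weyl form. Irreducible representations are classified by their central character, a linear form on the radical. The unitaries $\Phi(\rho(v))$ preserve smooth vectors.

A *seed* is such a space with a basis $e_j$, multipliers $d_j$ and a set of mutable indices. Mutation at $k$ with sign $\epsilon$ is given by
$$e_k'=-e_k,\qquad e_j'=e_j+[\epsilon\,\omega(e_j,e_k)/d_k]_+\,e_k,\qquad \rho'=\operatorname{Ad}\Phi(\epsilon\rho(e_k))^{\epsilon}\circ\rho .$$
The new logarithmic coordinates $\rho'(e'_j)$ do not depend on $\epsilon$. For $\epsilon=+$, on smooth vectors,
$$\rho'(v)=\rho(v)-d_k^{-1}\omega(v,e_k)\,\varphi(\rho(e_k)).\tag{2}$$

**Periodicity theorem.** *Suppose a sequence of mutations, followed by a relabelling, acts trivially on the classical cluster Poisson coordinates. When performed with the tropical signs, it returns the basis to itself, and the product of its dilogarithms is a scalar in every representation of the span of the mutable vectors.*

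For skew-symmetric seeds this is [KN, Theorem 4.5], the identity used in [SY]. In general, add frozen vectors to make $\omega$ nondegenerate and apply [FG09, Theorem 5.4]. Restricting to the mutable span gives almost every central character, and continuity gives all of them.

A special case is the pentagon identity. If $\omega(z,k)=d$ is the common multiplier, then, omitting $\rho$,
$$\Phi(z)\Phi(k)=\Phi(k)\Phi(k+z)\Phi(z).\tag{3}$$

To *glue* (amalgamate) seeds, take their direct sum and pass to the subspace in which identified frozen vectors have equal coefficients. A mutation in one piece changes vectors only by mutable vectors of that piece. Such mutations, and the periodicity theorem for them, therefore make sense for representations of the glued space.

### 2.3 Seeds of words

A *word* is a finite set of letters $p$ on an oriented interval or circle, each with a level $i_p\in\{1,\dots,r\}$ and a sign $\epsilon_p$. Its space consists of the piecewise constant $\mathfrak a$-valued functions $\mu$ that jump only at letters, with jumps $[\mu]_p=n_p(\mu)\alpha_{i_p}$. Write $\bar\mu_p$ for the mean of the two one-sided values. The form is
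$$\omega(\mu,\nu)=\tfrac12\sum_p\epsilon_p\big((\bar\mu_p,[\nu]_p)-([\mu]_p,\bar\nu_p)\big).\tag{4}$$

The basis vectors of level $i$ are $\alpha_i1_I$, where $I$ is a component of the complement of the level $i$ letters. They have multiplier $d_i$, and are frozen if $I$ contains an end of the interval. These are the seeds of [FG06]. Reversing both the orientation and all signs leaves the seed unchanged. Let $\delta_\lambda$ be the constant function $\lambda$.

We use two facts from [FG06].

**(W1)** Exchanging adjacent letters of opposite signs is the mutation at the vertex between them if their levels agree. Otherwise it does not change the seed. A braid move on a block of letters of one sign is a composition of mutations inside the block.

**(W2)** The evaluation map from the torus of a linear word to $G$ is invariant under these moves. It is injective if the letters of each sign form a reduced word. For a word of one sign, its Cartan part is given by the monomials with exponents $\delta_{\alpha_i}$.

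For a linear word of one sign, $\delta_\lambda$ is orthogonal to all mutable vectors. Hence braid moves preserve both $\delta_\lambda$ and the operator $\rho(\delta_\lambda)$.

### 2.4 Seeds of surfaces

A *chart* $\sigma$ of $S$ is an ideal triangulation with a choice, in each triangle, of an apex and a reduced word for $w_0$. We use the following facts from [GS]; see also [Ip20, §3] for the triangle seed.

**(S1)** The seed of a triangle is the seed of its word, written parallel to the base, together with $r$ frozen vectors on the base. Each base vector $y$ is attached to one letter $p$, and $\omega(y,\nu)=-\epsilon_pd_{i_p}n_p(\nu)$ for functions $\nu$. The space $\Lambda_\sigma$ is obtained by gluing triangles. A vertex on an edge that has level $i$ seen from one endpoint has level $i^*$ seen from the other.

**(S2)** The charts of a polygon are coordinate systems on one moduli space, and the transition maps are sequences of mutations.

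**(S3)** Consider a quadrilateral made of two triangles whose bases are opposite sides. Relabel the levels of one triangle by $*$. The seed is then that of a $+$ word adjacent to a $-$ word, with the base vectors added. The flip exchanges these two words by the moves in (W1).

**(S4)** Suppose all triangles at a corner of a polygon have their apex there. The constant function $\lambda$ on their concatenated word defines the *corner monomial*. It does not depend on the choice of such a chart.

A *realization* of $S$ is a family of representations $\rho_\sigma$ of the spaces $\Lambda_\sigma$ on one Hilbert space, related by the mutation rule whenever two charts differ in a triangle or a quadrilateral. We perform these moves in the polygon before gluing its sides, so self-folded triangles are allowed.

Relations among flips are generated by squares and pentagons [FST, Theorem 3.10]. By (S2) and periodicity, any one $\rho_\sigma$ therefore extends uniquely to a realization. The space $\mathcal H_{S,\chi}$ is the irreducible realization with central character $\chi$. A mapping class $g$ fixing $\chi$ acts by the unitary $U_g$ determined up to a phase by
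$$U_g\,\rho_\sigma(v)\,U_g^*=\rho_{g\sigma}(gv).\tag{5}$$

## 3. Two cyclic words moving through each other

Let $\mathbf u$ be a cyclic $+$ word and $\mathbf v$ a cyclic $-$ word, each containing every level. A *configuration* assigns positions $a_p\in\mathbb R$ to the letters. Within each sign the positions increase and span an interval of length less than $1$. Configurations form a convex set.

A generic configuration gives a word on $\mathbb R/\mathbb Z$, whose functions are
$$\mu(s)=\mu_0+\sum_pn_p\alpha_{i_p}\lfloor s-a_p\rfloor,\qquad \sum_pn_p\alpha_{i_p}=0.$$
We use the coordinates $(\mu_0,n_p)$ to identify all these spaces with one space $\Lambda(\mathbf u,\mathbf v)$. Define a surjection $J$ onto $\mathfrak a$ by
$$J\mu=\sum_{p\in\mathbf u}[\mu]_p.\qquad\text{Then}\quad\omega(\delta_\lambda,\mu)=(\lambda,J\mu).\tag{6}$$

A *wall* is a hyperplane $a_p=a_{\bar p}+m$, with $p\in\mathbf u$, $\bar p\in\mathbf v$ and $m\in\mathbb Z$. It is crossed *forwards* when $\bar p$ moves left past $p$. If both letters have level $i$, we call the crossing a *collision*, with vector
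$$\gamma=\alpha_i\big(\lfloor s-a_p\rfloor-\lfloor s-a_{\bar p}-m\rfloor\big).$$

Just before the collision, $\gamma$ is the basis vector between the two letters, and
$$\omega(\mu,\gamma)=\tfrac12\big(\mu(p-)+\mu(\bar p+),\alpha_i\big).$$
The only basis vectors pairing positively with $\gamma$ are thus its neighbours of level $i$. By (S1), this remains true when base vectors are present. Mutation with sign $+$ negates $\gamma$ and adds it to the neighbour on each side. The result is exactly the basis of the new word.

By (W1), then, $\omega$ is independent of the configuration. A forward collision replaces $\rho$ by $\operatorname{Ad}\Phi(\rho(\gamma))\circ\rho$, and other crossings do nothing.

Two walls that meet involve disjoint pairs of letters. Near their intersection the collision vectors have disjoint supports, so they are orthogonal. Consequently the transport of $\rho$ is independent of the path. Moreover each collision has a well-defined operator $X=\rho(\gamma)$, the same along its whole wall.

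Now move all $-$ letters left at unit speed from a generic configuration. Let $\gamma_1,\gamma_2,\dots$ be the successive collision vectors, $i_t$ their levels, and $L$ the number of collisions in one turn. Then
$$J\gamma_t=\alpha_{i_t},\qquad \gamma_{t+L}=\gamma_t+\delta_{\alpha_{i_t}}.\tag{7}$$
Put
$$U_t=\Phi(\rho(\gamma_1))\cdots\Phi(\rho(\gamma_t)),\qquad \rho_t=\operatorname{Ad}U_t\circ\rho,\qquad X_t=\rho_t(\gamma_t).$$
For a smooth vector $\psi$ let
$$f_t=\langle\psi,\varphi(X_t)\psi\rangle\ge0 .$$

## 4. The total interaction is finite

Call $(\mathbf u,\mathbf v)$ *summable* if $\sum_tf_t<\infty$ for every representation and every smooth vector. Changing the initial configuration adds or removes only finitely many collisions, so it does not affect this property.

Define $\varpi$ by $(\varpi,\alpha_i)=d_i$. By (2), (6) and (7),
$$\sum_{s\le t}f_s=\langle\psi,\rho(\delta_\varpi)\psi\rangle-\langle\psi,\rho_t(\delta_\varpi)\psi\rangle.\tag{8}$$

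**Proposition 1.** *If $\mathbf u$ and $\mathbf v$ are nonempty concatenations of reduced words for $w_0$, then $(\mathbf u,\mathbf v)$ is summable.*

*Proof.* **Step 1: two moves that commute with transport.** Consider a short block of $+$ letters with no $-$ letter inside.

First perform a braid move on the block. We can pass a $-$ letter through the block either before or after this move. By (W2), the two routes give the same classical map. By periodicity, they give the same operators.

Second, suppose the block consists of adjacent letters $p<p'$ of the same level, and let $z$ be the vector between them. *Merge* them by conjugating $\rho$ with $\Phi(\rho(z))$ and restricting to the subspace $n_p=0$. This subspace is the space of the word with $p$ deleted. A $-$ letter of the same level crosses $p'$ and $p$ with vectors $k$ and $k+z$, where $\omega(z,k)=d_{i_p}$. So (3) says precisely that merging commutes with this passage. Letters of other levels pass without collision.

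Both moves commute with collisions outside the block. They preserve the operators of those collisions and the operators $\rho(\delta_\lambda)$. By the symmetry in §2.3, the same holds for $-$ words.

Suppose a sequence of these moves takes $(\mathbf u,\mathbf v)$ to $(\mathbf u',\mathbf v')$. By (8):

- (a) If $(\mathbf u',\mathbf v')$ is summable, so is $(\mathbf u,\mathbf v)$.
- (b) The converse holds if $\Lambda(\mathbf u',\mathbf v')$ is nondegenerate.

For (b), the smaller space is an orthogonal direct summand of the larger one after the mutations. Tensor a given representation and smooth vector with a representation and smooth unit vector for the complement, then undo the mutations.

**Step 2: a summable pair.** Fix a reduced word $\mathbf i=i_1\cdots i_N$ for $w_0$. Take $\mathbf u=\mathbf i\,\mathbf i^*$ and any $\mathbf v$. Since $s_iw_0s_{i^*}=w_0$, any $N$ consecutive letters of $\mathbf u$ form a reduced word for $w_0$.

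Fix a letter $p$ of $\mathbf u$. By braid moves on the next $N$ letters, arrange that the next letter $p'$ has the same level as $p$. By Step 1, this does not change the collision operators of $p$. Put $p'$ so close to $p$ that no other collision occurs while a $-$ letter lies between them.

Let $z,k$ be as in Step 1, in the representation just before such a passage, and put $V=\Phi(k)\Phi(k+z)$. Identity (3) remains true with $z+s$ in place of $z$, for real $s$. Differentiate at $s=0$ and multiply on the right by $(V\Phi(z))^{-1}$. On smooth vectors this gives
$$\varphi(z)=\Phi(k)\,\varphi(k+z)\,\Phi(k)^*+V\varphi(z)V^*.$$

The first term on the right is $\varphi(X)$ for the collision with $p$. The second is $\varphi(z)$ after the passage. All other collision vectors are orthogonal to $z$.

Hence the nonnegative quantity $\langle\psi,\varphi(\rho_t(z))\psi\rangle$ drops at each passage by exactly the term $f_t$ belonging to $p$, and is otherwise constant. The terms belonging to $p$ therefore have a finite sum. This holds for each $p$, so $(\mathbf i\,\mathbf i^*,\mathbf v)$ is summable.

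**Step 3: reduction to elliptic words.** Since $w_0$ has a reduced word ending in any given letter, braid moves and merges reduce any concatenation of reduced words for $w_0$ to $\mathbf i$.

Let $\mathbf u_0$ be a shortest cyclic word reachable from $\mathbf i$, and let $u\in W$ be its product from some starting point. It contains every level. By Tits' solution of the word problem, every rotation of every word reachable from $\mathbf u_0$ is reduced.

Suppose $s$ is a simple reflection with $sus\neq u$ and $\ell(sus)\le\ell(u)$. Then $u$ has a reduced word beginning or ending with $s$. Rotating it gives a word for $sus$, so $\ell(sus)=\ell(u)$. The same argument then applies to $sus$.

By [GP, Theorem 3.2.9], conjugations of this kind reach an element of minimal length in the conjugacy class. So $u$ already has minimal length. A minimal length element with full support is not conjugate into a proper parabolic subgroup [GP, Proposition 3.1.12]. Hence $u$ fixes no nonzero vector of $\mathfrak a$. Choose a $-$ word $\mathbf v_0$ in the same way.

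**Step 4: $\Lambda(\mathbf u_0,\mathbf v_0)$ is nondegenerate.** Let $\mu$ be in the radical. By (6), $J\mu=0$. So $\mu=\mu^++\mu^-$, where $\mu^\pm$ jumps only at $\pm$ letters.

The total jump of $(\mu,\nu)$ around the circle is zero for any two functions. With (4), this shows that functions of the two kinds are orthogonal, and that
$$\omega(\mu^+,\nu^+)=\sum_p(\bar\mu^+_p,[\nu^+]_p).$$
This vanishes for all $\nu^+$, so $(\bar\mu_p^+,\alpha_{i_p})$ depends only on $i_p$. Write it as $(\lambda,\alpha_{i_p})$.

At each $+$ letter, $\mu^+-\lambda$ then changes by the reflection $s_{i_p}$. Since $u$ has no nonzero fixed vector, $\mu^+=\lambda$. Likewise $\mu^-$ is constant, and (6) gives $\mu=0$.

By Step 2 and (b), $(\mathbf u_0,\mathbf v_0)$ is summable. The proposition follows from (a). ∎

## 5. Asymptotic completeness

In this section we omit $\rho$ from the notation. Choose a linear section $\lambda\mapsto x_\lambda$ of $J$. Adding constant functions, we may make its image isotropic.

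By (6) and the Stone–von Neumann theorem, $\mathcal H=L^2(\mathfrak a)\otimes\mathcal H_0$, with $x_\lambda=(\lambda,\boldsymbol x)$ and $\delta_\lambda=(\lambda,\boldsymbol\delta)$. Here $\boldsymbol x$ is the position operator and $\boldsymbol\delta=2\pi i\hbar\nabla$. The free evolution $Z=\exp(i|\boldsymbol\delta|^2/4\pi\hbar)$ satisfies
$$Z^{-n}vZ^n=v+n\delta_{Jv}.\tag{9}$$
Let $\mathcal H_C$ be the range of $1_C(\boldsymbol\delta)$.

**Proposition 2.** *If $(\mathbf u,\mathbf v)$ is summable, then $U_{nL}^*$ converges strongly to a unitary $\Omega:\mathcal H\to\mathcal H_C$. On $\mathcal H_C$, the operators $U_{nL}$ converge strongly to $\Omega^{-1}$.*

*Proof.* **Step 1: convergence of $U_t$ on $\mathcal H_C$.** Let $\xi$ be smooth, with compact $\boldsymbol\delta$-spectrum in $C$. Choose $\eta>0$ so that every $\delta_{\alpha_i}$ is below $-2\eta$ on this spectrum.

For fixed $t$, the operator $\gamma_{t+nL}=\gamma_t+n\delta_{\alpha_{i_t}}$ is the position at time $n$ of a free particle with velocity $\delta_{\alpha_{i_t}}$. Nonstationary phase [RS, Theorem XI.14] gives
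$$\|1_{[-n\eta,\infty)}(\gamma_{t+nL})\,\xi\|=O(n^{-2}).$$
By (1), $\sum_t\|(\Phi(\gamma_t)-1)\xi\|<\infty$. Thus $U_t\xi$ converges, and by density this holds for all $\xi\in\mathcal H_C$. If the limit is $\psi$, then $U_t^*\psi\to\xi$.

It remains to fix a smooth $\psi$, put $\psi_t=U_t^*\psi$, and show that $\psi_{nL}$ converges to a vector in $\mathcal H_C$. We have
$$f_t=\|\varphi(\gamma_t)^{1/2}\psi_t\|^2=\|\varphi(\gamma_t)^{1/2}\psi_{t-1}\|^2,\qquad\|\psi_t-\psi_{t-1}\|\lesssim f_t^{1/2}.\tag{10}$$

**Step 2: the variables in $\ker J$ do not escape.** Let $v\in\ker J$ and $|s|\le1$. The numbers $c_t=-2\pi\hbar\,\omega(v,\gamma_t)$ are periodic in $t$, and
$$\langle\psi_t,e^{isv}\psi_t\rangle=\Big\langle\psi_{t-1},\frac{\Phi(\gamma_t)}{\Phi(\gamma_t+c_ts)}\,e^{isv}\psi_{t-1}\Big\rangle .$$
By (1),
$$|\Phi(z)/\Phi(z+c_ts)-1|\lesssim|s|\,\varphi(z)^{1/2}\varphi(z+c_ts)^{1/2}.$$
Also $\varphi(\gamma_t+c_ts)^{1/2}e^{isv}=e^{isv}\varphi(\gamma_t)^{1/2}$. So the expectation of $e^{isv}$ changes by $O(|s|f_t)$ at step $t$. Summing gives
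$$\sup_t\|(e^{isv}-1)\psi_t\|^2\lesssim|s|.$$

Take a basis $v_1,\dots,v_m$ of $\ker J$ and put $R=e^{-\varepsilon v_1^2}\cdots e^{-\varepsilon v_m^2}$. Each factor is a Gaussian average of the unitaries $e^{isv_k}$. Hence
$$\sup_t\|(1-R)\psi_t\|\to0\quad\text{as }\varepsilon\to0.\tag{11}$$
It now suffices to prove, for fixed $\varepsilon$, that $R\psi_{nL}$ converges to a vector in $\mathcal H_C$. Note that $R$ commutes with $Z$.

**Step 3: a weighted bound.** Let $\theta(z)=\pi^{-1/2}\int_z^\infty e^{-w^2}dw$. Let $Y$ be a product of $R$ and finitely many operators of the form $\theta(v)$ or $1-\theta(v)$. We claim:

> If $J(\ell_1+\ell_2)=b\alpha_i$, then $e^{\ell_1}Ye^{\ell_2}$ is a bounded form in either of the following cases: $b\ge0$ and $Y$ has a factor $\theta(v)$ with $Jv=\alpha_i$; or $b\le0$ and $Y$ has a factor $1-\theta(v)$ with $Jv=\alpha_i$.

Write $Y=\prod_kh_k(w_k)$. We can write $\ell_1+\ell_2=\sum b_kw_k$ using only the distinguished factor, with coefficient $b$, and the Gaussian factors of $R$. For real $s$ the Weyl relations give
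$$e^{is\ell_1}Ye^{is\ell_2}=e^{ias^2}\prod_kh_k(w_k+a_ks)\,e^{isb_kw_k}$$
with real constants $a,a_k$.

Each $h_k(z)$ and each $e^{b_kz}h_k(z)$ is entire and bounded on horizontal strips. So the right side continues boundedly to $s=-i$. Testing against vectors with compact spectrum for $\ell_1$ and $\ell_2$, respectively, proves the claim.

**Step 4: the state enters the chamber.** Let $t_j$ be the first time after $t$ with level $j$. Suppose vectors $y_t$ satisfy $Jy_t=\alpha_j$ and $y_{t+L}=y_t+\delta_{\alpha_j}$.

By Step 3, $(1-\theta(y_t))R\,(1+e^{-\gamma_{t_j}})$ is bounded. The bound is uniform in $t$, because increasing $t$ by $L$ conjugates this operator by $Z$. By (1) and (10),
$$\|(1-\theta(y_t))R\psi_t\|\lesssim f_{t_j}^{1/2}+\|\psi_{t_j}-\psi_t\|\to0 .$$

Define
$$B_t=\theta(\gamma_{t_1})\cdots\theta(\gamma_{t_r})\,R,\qquad P_n=Z^{-n}1_C(\boldsymbol x)Z^n .$$
Apply the last estimate to $\gamma_{t_j}$ and to $x_{\alpha_j}+n\delta_{\alpha_j}$, using $1_{[0,\infty)}\le2(1-\theta)$. We obtain
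$$(B_t-R)\psi_t\to0,\qquad(1-P_n)R\psi_{nL}\to0.\tag{12}$$

**Step 5: the antisymmetric part converges.** For $nL<t\le(n+1)L$ put $x^{(t)}=x_{\alpha_{i_t}}+n\delta_{\alpha_{i_t}}$. We claim that
$$B_t-B_{t-1}\Phi(\gamma_t)=\operatorname{sech}(\kappa x^{(t)})\,A_t\,\varphi(\gamma_t)^{1/2},\qquad\sup_t\|A_t\|<\infty.\tag{13}$$
By conjugation with $Z$, it suffices to treat a fixed $t$. Write $x=x^{(t)}$ and $\gamma=\gamma_t$, and split the left side into two terms.

The term $B_t-B_{t-1}$ has a factor
$$\theta(\gamma')-\theta(\gamma)=(1-\theta(\gamma))-(1-\theta(\gamma')),$$
where $J\gamma'=J\gamma$. So Step 3 applies for either sign of $b$, and $\cosh(\kappa x)(B_t-B_{t-1})(1+e^{-\gamma})$ is bounded. By (1), $(1+e^{-z})^{-1}\lesssim\varphi(z)^{1/2}$. This gives the required factorization of the first term.

The other term is $B_{t-1}(1-\Phi(\gamma))$. By Step 3, both $e^{\kappa x}B_{t-1}$ and $e^{-\kappa x}B_{t-1}e^{\kappa\gamma}$ are bounded. Hence so is $\cosh(\kappa x)B_{t-1}\min(1,e^{\kappa\gamma})$. The last estimate in (1) now proves (13).

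Let $\Pi$ be the projection onto functions antisymmetric under the action of $W$ on $L^2(\mathfrak a)$. It commutes with $Z$. For $\xi$ in its range,
$$\sum_t\|\operatorname{sech}(\kappa x^{(t)})\xi\|^2\lesssim\|\xi\|^2.\tag{14}$$

To see this, note that $\xi$ is odd in the direction $\alpha_i$. On odd functions of one variable, the free propagator at time $n\ne0$ has kernel bounded by a constant times $|n|^{-3/2}|x||x'|$. Put $T_n=\operatorname{sech}(\kappa x_{\alpha_i})Z^n(1-s_i)/2$. Then
$$\|T_nT_m^*\|\lesssim(1+|n-m|)^{-3/2},$$
and Schur's test gives (14).

Since $\psi_{t-1}=\Phi(\gamma_t)\psi_t$, the operator in (13) sends $\psi_t$ to $B_t\psi_t-B_{t-1}\psi_{t-1}$. By (10), (14) and Cauchy–Schwarz,
$$\|\Pi(B_{t'}\psi_{t'}-B_t\psi_t)\|\lesssim\Big(\sum_{t<s\le t'}f_s\Big)^{1/2}.$$
Together with (12), this shows that $\Pi R\psi_t$ converges to some vector $\zeta$.

**Step 6: conclusion.** The $W$-translates of $C$ are disjoint, so $P_n=|W|P_n\Pi P_n$. By (12),
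$$R\psi_{nL}=|W|\,P_n\Pi R\psi_{nL}+o(1)=|W|\,P_n\zeta+o(1).$$
Finally, $P_n=1_C(\boldsymbol\delta+\boldsymbol x/n)$ is conjugate to $1_C(\boldsymbol\delta)$ by a unitary $e^{ia|\boldsymbol x|^2/n}$, which tends strongly to $1$. Thus $R\psi_{nL}\to|W|\,1_C(\boldsymbol\delta)\zeta\in\mathcal H_C$. ∎

## 6. Proof of Theorem A

### 6.1 Adapted charts

Call a chart of $S'$ *adapted* if no edge has both ends in $\{o_+,o_-\}$, and each triangle at $o_\pm$ has its apex there. Such charts exist under our hypotheses. Join each $o_\pm$ to an old marked point, enclose these two arcs in self-folded triangles, and extend to a triangulation.

Any two adapted charts are connected by flips and redecorations through adapted charts. This follows from Mosher's combing procedure [Mo]. It introduces an oriented arc by repeatedly flipping the first edge that the arc crosses, and every new edge has an end at the initial point of the arc. Apply it in turn to the arcs of the second triangulation, each oriented away from an old marked point.

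In an adapted chart $\sigma'$, the triangles around $o_+$ and $o_-$ give cyclic words $\mathbf u$ and $\mathbf v$. We relabel $\mathbf v$ by $*$. Both are concatenations of reduced words for $w_0$.

Regluing along $c$ turns these two stars into an annulus. Shuffling their triangles, while keeping their bases and words, triangulates the annulus and gives a chart $\sigma$ of $S$. We call $\sigma$ a *shuffle* of $\sigma'$.

By (S3), a realization passes from one shuffle to another by the transport of §3. One forward turn is a Dehn twist along $c$, which we call $D$. By the symmetry in §2.3, its direction depends only on the orientation of $S$.

Let $\Lambda_{\rm out}$ be the span of all basis vectors not belonging to these words. Then
$$\Lambda_{\sigma'}=\Lambda(\mathbf u)\oplus\Lambda(\mathbf v)\oplus\Lambda_{\rm out},\qquad\Lambda_\sigma=\Lambda(\mathbf u,\mathbf v)\oplus\Lambda_{\rm out}.$$
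Extend $J$ by zero on $\Lambda_{\rm out}$. Formulas (6) and (9) remain true. Define
$$\iota:\Lambda_{\sigma'}\to\Lambda_\sigma,\qquad\iota(\mu^+,\mu^-,y)=(\mu^++\mu^-,y).$$

This map preserves $\omega$. Indeed, functions of the two kinds are orthogonal, as in Step 4 of Proposition 1, and outer vectors pair only with jumps. The image of $\iota$ is $\ker J$, and $\iota$ is compatible with the identifications of §3.

Given a realization of $S$, define
$$\rho'_{\sigma'}(v)=\lim_{n\to\infty}\rho_{D^n\sigma}(\iota v)=\Omega^{-1}\rho_\sigma(\iota v)\,\Omega.\tag{15}$$
The unitaries $e^{i\rho_\sigma(\iota v)}$ commute with $\boldsymbol\delta$ and so preserve $\mathcal H_C$. Propositions 1 and 2 therefore show that the limit exists in the strong resolvent sense and has the stated value.

### 6.2 The limits form a realization of $S'$

First, (15) is independent of the shuffle. Two shuffles differ by finitely many collisions. After $n$ turns, the corresponding unitaries $\Phi(X_t)$ tend strongly to $1$, by (1) and $f_t\to0$.

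Next, let adapted charts $\sigma'_1,\sigma'_2$ differ in one triangle or quadrilateral $Q$. Any two corners of $Q$ are joined by an edge in one of the charts. So $Q$ has at most one corner in $\{o_+,o_-\}$.

Choose shuffles $\sigma_1,\sigma_2$ that agree outside $Q$ and insert no triangle along its diagonal. Then $Q$ is also a polygon in $S$. On both surfaces the move has the form
$$\rho_2(v)=K\rho_1(mv)K^*.\tag{16}$$
Here $K$ is a product of dilogarithms of vectors in the mutable span of $Q$. The linear map $m$ acts only on the space of $Q$ and preserves the coefficients of its frozen vectors.

We check that $\iota$ respects (16). Regard $\Lambda_{\sigma'}$ and $\Lambda_\sigma$ as subspaces of the direct sum of the spaces of all triangles. In these terms $\iota$ adds a constant function to each triangle of the annulus. The constant is the value of the function of the opposite sign on the edge where that triangle is inserted.

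None of these edges is interior to $Q$. Hence the constants are unaffected by $m$, and $\iota$ fixes the mutable vectors of $Q$. The term added inside $Q$, if any, is the exponent of a corner monomial. It is orthogonal to all mutable vectors of $Q$, so by (S4) it is preserved by $m$. Thus $m\iota=\iota m$.

Apply (16) to $\iota v$ in the charts $D^n\sigma_1,D^n\sigma_2$ and let $n\to\infty$. Bounded continuous functions respect strong resolvent convergence, so each factor of $K$ converges strongly. The limit is (16) for $\rho'_{\sigma_1'}$ and $\rho'_{\sigma_2'}$.

Since adapted charts are connected, all the representations (15) belong to one realization $\rho'$ of $S'$. It involves no choices. This proves assertion (3).

### 6.3 Decomposition and equivariance

Let $\rho$ be irreducible. The vectors $x_\lambda,\delta_\lambda$ span a symplectic subspace $V\subset\Lambda_\sigma$. Hence $V^\perp$ acts irreducibly on $\mathcal H_0$, and
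$$\operatorname{im}\iota=\ker J=\{\delta_\lambda\}\oplus V^\perp .$$

Diagonalize $\boldsymbol\delta$ by the Fourier transform. Then $\Omega$ identifies $\mathcal H$ with $\int_C^\oplus\mathcal H_0\,d\lambda$, and by (15) $\rho'$ acts irreducibly on each fibre.

The Casimirs at $o_+$ and $o_-$ are the constant functions for $\mathbf u$ and $\mathbf v$. Their values are $\lambda$ and, after undoing the relabelling, $\lambda^*$. At an old marked point, the description of $\iota$ in §6.2 adds exactly the corner monomials of the newly inserted triangles. So the old Casimirs keep the values $\chi$. This gives the direct integral.

Let $g$ be as in (1), inducing $g'$ on $S'$. It commutes with $D$ and carries shuffles of $\sigma'$ to shuffles of $g'\sigma'$. Taking limits in (5) gives
$$U_g\,\rho'_{\sigma'}(v)\,U_g^*=\rho'_{g'\sigma'}(g'v).$$
In particular $U_g$ commutes with the Casimirs at $o_+$, so it is decomposable. On almost every fibre it satisfies the defining relation (5) of $U_{g'}$. This proves assertion (1).

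Under the identifications of §3, $D$ acts by $v\mapsto v+\delta_{Jv}$. By (5) and (9) we may therefore take $U_D=U_LZ^{-1}$. By (7),
$$U_{(n+1)L}=U_LZ^{-1}U_{nL}Z.$$
Taking adjoints and limits gives $\Omega U_D=Z^{-1}\Omega$, which is assertion (2). ∎

## 7. Proof of Theorem B

We recall the cluster description of positive representations, due to Schrader–Shapiro in type $A$ and to Ip [Ip18] and Goncharov–Shen [GS] in general.

- $\mathcal P_\lambda$ is the irreducible realization of a once-punctured disc with two boundary marked points. Its puncture Casimir is $\lambda$, and its central elements $K_iK_i'$ equal $1$. Up to equivalence it depends only on $W\lambda$.
- The generators $E_i,K_i$ belong to one boundary marked point, and $F_i,K_i'$ to the other. Take a chart in which all triangles at the point have their apex there, and let $e_0,\dots,e_n$ be the vectors of the relevant level in the word around it. Up to normalization, the two generators are
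$$\sum_{k<n}e^{\rho(e_0+\dots+e_k)}\qquad\text{and}\qquad e^{\rho(e_0+\dots+e_n)}.\tag{17}$$
- These elements are independent of the chart. Gluing two discs along a boundary edge realizes the coproduct.

As usual, sums of positive operators are form sums. Mutations at $e_1,\dots,e_{n-1}$ turn the sum in (17) into a single exponential, for which the cluster Schwartz space of [FG09] is a core. The intertwiners preserve that space. Thus chart independence holds for the self-adjoint operators themselves.

Let $S$ be the twice-punctured disc obtained by gluing. Its realization on $\mathcal P_\lambda\otimes\mathcal P_\mu$ is irreducible. Indeed, the exponents of the central elements $K_iK_i'$ project onto a basis of the frozen directions on the glued edge. Modulo central vectors, every vector of the direct sum therefore lies in the glued space.

Let $c$ surround both punctures. Then $S'$ is the disjoint union of a once-punctured disc with two boundary marked points and a three-punctured sphere. Theorem A applies.

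Fix one boundary marked point $s$. Choose an adapted chart with a single triangle at $s$, with apex $s$, whose base is the loop around $o_+$ based at the other marked point. The vectors in (17) lie in this triangle and off its base. They are fixed by $\iota$ and orthogonal to all collision vectors. By (15), they have the same operators in $\rho$ and in $\rho'$.

Hence the generators at $s$ for $S$ equal the generators at $s$ for $S'$. The same argument applies at the other marked point. It uses a different chart, but by §6.2 it gives the same realization $\rho'$.

In particular $K_iK_i'=1$ for $\rho'$. The fibre over $\nu\in C$ is therefore $\mathcal P_\nu\otimes\mathcal M_{\lambda\mu}^\nu$, with the quantum group acting on the first factor. The second factor is the irreducible realization of the sphere with Casimirs $\lambda,\mu,\nu^*$. Its seed has dimension $2N+r$ and radical of dimension $3r$, so $\mathcal M^\nu_{\lambda\mu}\cong L^2(\mathbb R^{N-r})$. ∎

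The generators of the modular dual quantum group are positive powers of the normalized $E_i,F_i,K_i$. So the same unitary decomposes the tensor product as a representation of the modular double.
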